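\documentclass[11pt,a4paper]{article}
\usepackage[margin=23mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Lag}{\mathscr{L}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Cc}{\widetilde{C}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\dd}{\mathrm{d}}
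\newcommand{\lau}{(\!(\hbar)\!)}

\begin{document}

\title{\textbf{The quantum effective Lagrangian 1-form\\
\large -- All-loop periods of Hitchin's integrable system --}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the quantum corrections to the Lagrangian $1$-form of Hitchin's integrable system, modulo total derivatives, to all orders in $\hbar$. The result holds for every simple group $G$ and every hyperbolic compact or punctured Riemann surface, with regular semisimple residues at the marked points. On a Liouville torus, the loop expansion at fixed energies defines a closed formal $1$-form. We prove that its periods are the WKB periods of an oper for the Langlands dual group. The Bohr--Sommerfeld periods of a system of $n$ partial differential equations in $n$ variables are thus given by an ordinary differential equation on the curve. The proof uses no separation of variables. It evaluates a Hecke operator by formal stationary phase at a non-degenerate saddle point. Without marked points, we deduce that the quantum periods derive from a Yang--Yang function which is the generating function of the space of opers. This is the perturbative form of a conjecture of Nekrasov, Rosly and Shatashvili.
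\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and summary of main results}

A Lagrangian multiform \cite{LN} encodes a whole integrable hierarchy in one differential form which is closed on solutions. For a finite-dimensional system, the on-shell action of a path in multi-time is then unchanged by deformations of the path. One of the long-standing aims of the theory is to find the quantum counterpart of this property and to compute with it. Quadratic Lagrangians were treated in \cite{KN}, and a cohomological quantisation of the KdV multiform was recently given in \cite{Ya}. Two lines of work make Hitchin's system \cite{H} the natural next case.

\medskip

The first is the work of Caudrelier, Harland, Singh and Vicedo \cite{CHSV}. Starting from $3$d mixed BF theory, they obtained the Lagrangian $1$-form
\begin{equation}\label{LH}
\Lag_{\rm H}=\frac{1}{2\pi i}\oint\big\langle L^0,\dd\gamma\,\gamma^{-1}\big\rangle+\sum_\alpha\big\langle\Lambda_\alpha,\varphi_\alpha^{-1}\dd\varphi_\alpha\big\rangle-H_i\,\dd t^i
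\end{equation}
for the Hitchin hierarchy on a curve $C$. Here $\gamma$ is the transition function of a $G$-bundle, $L^0$ is the Lax matrix, and the middle terms describe coadjoint orbits at marked points. They end by proposing the quantisation of this multiform as a central problem.

The second is the operator quantisation of Beilinson and Drinfeld \cite{BD}, in which the eigenvalues of the Hamiltonians are labelled by opers on $C$ for the Langlands dual group. Gauge theory predicts that the oper does more than label them. According to \cite{NS,MM,NRS}, the exact Bohr--Sommerfeld periods of the quantum system should be WKB periods of the oper, and its Yang--Yang function should be the generating function of the space of opers. The known approach to such statements is separation of variables, which reduces the eigenvalue problem to one dimension. It is available in various cases of type $A$, see \cite{Sk,Fr1,KT,Te}. To our knowledge there is no separation of variables for general $G$, and the prediction has been proved in that generality only at the classical level \cite{DP}.

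\medskip

In this paper we prove the prediction to all orders in $\hbar$, for every simple $G$. In doing so we determine the quantum corrections to \eqref{LH}. We now summarise the results, leaving the marked points to the main text.

Let $X$ be a Liouville torus, and fix eigenvalues $E_i$ of the quantum Hamiltonians. We show in \S\ref{sec:eff} that the multi-time Schr\"odinger equations have a formal solution $\exp\big(\hbar^{-1}\int\Lag_\hbar\big)$, where
\begin{equation}\label{Leff}
\Lag_\hbar=\varpi-E_i\,\dd t^i,\qquad \varpi=\varpi_0+\hbar\varpi_1+\hbar^2\varpi_2+\cdots
\end{equation}
is a unique closed $1$-form which reduces to \eqref{LH} at $\hbar=0$. We call it the \emph{effective Lagrangian $1$-form}, and we call $\varpi_k$ its $k$-loop term. Each $\varpi_k$ is a rational form on $X$. Up to total derivatives, the content of $\Lag_\hbar$ lies in the periods of $\varpi$.

The eigenvalues $E_i$ also define an oper. On the cameral curve $\Cc\to C$ it can be diagonalised order by order in $\hbar$, which gives a Cartan-valued formal $1$-form $b$. The periods of $b$ are the WKB periods, or Voros periods \cite{Vo}. The two sides are linked by an Abel--Jacobi map $u$, which sends a point of $\Cc$ to the translation of $X$ given by a Hecke modification at that point. The modification is labelled by the highest root $\lambda$ of the dual Lie algebra. Our main result, Theorems \ref{thm:main} and \ref{thm:periods}, is that
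\begin{equation}\label{main intro}
\oint_{u(c)}\varpi=\oint_c\langle\lambda,b\rangle \pmod{\pi i\hbar\,\ZZ}
\end{equation}
for every cycle $c$ on the cameral curve. The cycles $u(c)$ span $H_1(X,\QQ)$. The ambiguity affects only the one-loop term, where it is the usual Maslov sign. In Theorem \ref{thm:YY} we show that the periods \eqref{main intro} derive from a single Yang--Yang function. Examples are given in \S\ref{sec:ex}, and a local computation is deferred to Appendix \ref{app}.

\medskip

The proof rests on the Hecke eigenproperty of \cite{BD}, which we quote. That Hecke modifications act on Hitchin fibres by translations is well known \cite{LOZ,DP}, and the semiclassical limit of Hecke operators is discussed in \cite{GW}. The differential equation satisfied by Hecke operators is studied in \cite{EFK}. The idea of relating such an equation to B\"acklund transformations goes back to the theory of Baxter's $Q$-operator \cite{PG,KS}. Formal diagonalisation of connections with a small parameter is classical; see \cite{Ar} for its use in this context. The new step is to show that the Hecke operator has a non-degenerate saddle point with a non-zero contribution, for every $G$, and that the Feynman expansion around this saddle changes $\varpi$ only by a total derivative.

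All our statements concern formal series in $\hbar$. We define the loop expansion by the Schr\"odinger equations that a path integral is meant to solve. We do not construct a measure on paths, and we make no claim about instanton counting.

\section{Effective Lagrangian 1-forms}\label{sec:eff}

\subsection{Formal 1-forms}

Let $X$ be a smooth irreducible complex variety. A \emph{formal $1$-form} on $X$ is a series $\eta=\sum_{k\ge0}\hbar^k\eta_k$ of rational $1$-forms. It is called closed, or regular, if every $\eta_k$ is. To a closed $\eta$ we attach the module with flat connection
\[
\mathcal E(\eta)=\CC(X)\lau\,e_\eta,\qquad \hbar\nabla(fe_\eta)=(\hbar\,\dd f+f\eta)\,e_\eta .
\]
The generator $e_\eta$ stands for $\exp(\hbar^{-1}\int\eta)$. If $f\ne0$, then $fe_\eta$ obeys the same differential equations as $e_{\eta+\hbar\,\dd\log f}$.

\begin{definition}\label{def:equiv}
Two formal $1$-forms are \emph{equivalent}, written $\eta\simeq\eta'$, if $\eta-\eta'=\frac\hbar2\,\dd\log f$ for some non-zero $f\in\CC(X)\lau$.
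\end{definition}

Explicitly, the difference is $\frac\hbar2\,\dd\log f_0+\sum_{k\ge2}\hbar^k\dd R_k$ with $f_0$ and $R_k$ rational functions. Equivalent forms therefore have the same periods modulo $\pi i\hbar\ZZ$.

\subsection{The quantum closure relation}

Let $M$ be a smooth variety of dimension $n$. Write $\pi:T^*M\to M$ for the projection and $\vartheta=p_\mu\dd q^\mu$ for the Liouville form. Let $\hat H_1,\dots,\hat H_n$ be commuting differential operators on $M$, of orders $n_i$ and with principal symbols $H_i$. Fix $E_i\in\CC[[\hbar]]$. Let $X^\circ$ be a connected open subset of the level set $H_i=E_i(0)$ along which $(\pi,H):T^*M\to M\times\CC^n$ is \'etale. Then $X^\circ$ is Lagrangian and \'etale over $M$, so the $\hat H_i$ act on the modules $\mathcal E(\eta)$.

\begin{proposition}\label{prop:WKB}
There is a unique closed formal $1$-form $\varpi$ on $X^\circ$ such that $\varpi_0=\vartheta$ and
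\begin{equation}\label{eigen}
\hbar^{n_i}\hat H_i\,e_\varpi=E_i\,e_\varpi,\qquad i=1,\dots,n.
\end{equation}
It is regular on $X^\circ$. Uniqueness continues to hold after any extension of the field of constants.
\end{proposition}

\begin{proof}
The Hamiltonian vector fields $\xi_i$ of the $H_i$ form a commuting frame on $X^\circ$. For a closed $\eta$ with $\eta_0=\vartheta$, define $\rho_i(\eta)$ by $\hbar^{n_i}\hat H_ie_\eta=\rho_i(\eta)e_\eta$. Then $\rho_i(\eta)=E_i+O(\hbar)$, and the Leibniz rule gives
\begin{subequations}
\begin{align}
\hbar^{n_i}\hat H_i(fe_\eta)&=\big(\rho_i(\eta)f+\hbar\,\xi_if+\hbar^2\mathcal R_if\big)e_\eta,\label{leib a}\\
\rho_i(\eta+\hbar^k\kappa)&=\rho_i(\eta)+\hbar^k\kappa(\xi_i)+O(\hbar^{k+1}).\label{leib b}
\end{align}
\end{subequations}
Here $k\geq1$, the form $\kappa$ is closed, and $\mathcal R_i$ is a power series of differential operators annihilating constants. Uniqueness follows from \eqref{leib b}, applied at the first order where two solutions differ.

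For existence, start with $\eta=\vartheta$. Suppose that $\eta$ is closed and regular, and that $\rho_i(\eta)=E_i+\hbar^kr_i+O(\hbar^{k+1})$. Applying $[\hat H_i,\hat H_j]=0$ to $e_\eta$ and using \eqref{leib a} gives $\xi_ir_j=\xi_jr_i$. Since the $\xi_i$ commute, the regular form $\kappa$ defined by $\kappa(\xi_i)=-r_i$ is closed. By \eqref{leib b}, the form $\eta+\hbar^k\kappa$ solves \eqref{eigen} to one more order.
\end{proof}

We define $\Lag_\hbar$ on $X^\circ\times\CC^n$ by \eqref{Leff}. Its closedness is the quantum closure relation: the amplitude $\Psi=\exp\big(\hbar^{-1}\int_\Gamma\Lag_\hbar\big)$ depends only on the homotopy class of the path $\Gamma$. By \eqref{eigen}, this amplitude solves $\hbar\,\partial_{t^i}\Psi=-\hbar^{n_i}\hat H_i\Psi$.

If the $\hat H_i$ act on sections of a line bundle, we trivialise the bundle on an open set. A change of trivialisation replaces $\varpi$ by an equivalent form.

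\subsection{Integration at a saddle point}

We record the formal stationary phase formula in a form which keeps track of rationality. Let $U\to Y$ be a smooth morphism of smooth irreducible affine varieties, of relative dimension $m$, with a section $\sigma$. Let $y=(y_1,\dots,y_m)$ be \'etale fibre coordinates vanishing on $\sigma(Y)$.

\begin{lemma}\label{lem:gauss}
Let $\eta$ be a closed regular formal $1$-form on $U$. Suppose that the restriction of $\eta_0$ to the fibres vanishes on $\sigma(Y)$, with invertible Hessian matrix $Q$. Put
\[
\Theta=\sigma^*\eta-\tfrac\hbar2\,\dd\log\det Q .
\]
Then there is a $\CC\lau$-linear map $\int_\sigma:\Omega^m_{U/Y}(U)\lau\,e_\eta\to\mathcal E(\Theta)$ with the following properties. It vanishes on fibrewise exact forms, it commutes with differential operators on $Y$, and
\begin{equation}\label{gauss leading}
\int_\sigma f\,\dd^my\;e_\eta=\big(\sigma^*f+O(\hbar)\big)e_\Theta\qquad\text{for }f\in\mathcal O(U).
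\end{equation}
\end{lemma}

\begin{proof}
In the formal neighbourhood of $\sigma(Y)$ we can write $\eta=\sigma^*\eta+\dd\Sigma$, where $\Sigma\in\mathcal O(Y)[[y,\hbar]]$ vanishes at $y=0$. Let $\langle P\rangle$ denote the value of $\exp\big(\!-\frac\hbar2Q^{-1}(\partial_y,\partial_y)\big)P$ at $y=0$, and set
\[
\int_\sigma f\,\dd^my\;e_\eta=\Big\langle f\exp\big(\hbar^{-1}(\Sigma-\tfrac12\,y\cdot Qy)\big)\Big\rangle\,e_\Theta .
\]
Give $y$ weight $1$ and $\hbar$ weight $2$. The exponent has positive weight and $\langle\,\cdot\,\rangle$ preserves weight. So the right-hand side is a well-defined element of $\mathcal O(Y)\lau e_\Theta$, and \eqref{gauss leading} holds. The other two properties follow from
\[
\big\langle\partial_{y_j}P+\hbar^{-1}(Qy)_jP\big\rangle=0,\qquad
\partial_s\frac{\langle P\rangle}{\sqrt{\det Q}}=\frac{\big\langle\partial_sP+\frac1{2\hbar}(y\cdot\partial_sQ\,y)P\big\rangle}{\sqrt{\det Q}},
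\]
where $P$ is polynomial in $y$ and $s$ is a coordinate on $Y$. These are algebraic identities. They hold for convergent Gaussian integrals, and hence in general.
\end{proof}

\section{Hitchin's system and its quantisation}

\subsection{Geometric setup}

Let $G$ be a complex simple group of adjoint type. The Hitchin system of an isogenous group is an \'etale cover of the one for $G$, so this is no restriction. Let $T$ be a maximal torus, $W$ the Weyl group and $N$ a maximal unipotent subgroup normalised by $T$. Let $C$ have genus $g$ and canonical bundle $K$, and let $D\subset C$ be a finite, possibly empty, set with $2g-2+|D|>0$.

We denote by $\mathcal B$ the stack of $G$-bundles $\mathcal P$ on $C$ with a reduction to $N$ at each point of $D$. A point of $T^*\mathcal B$ is a pair $(\mathcal P,L)$, where $L$ is a section of $\ad^*\mathcal P\otimes K(D)$ whose residues annihilate $\mathrm{Lie}\,N$. The Hitchin map is
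\[
h:T^*\mathcal B\longrightarrow\Hit=\bigoplus_jH^0\big(C,K(D)^{d_j}\big),
\]
where $d_j$ are the degrees of the basic invariants. By Riemann--Roch, $\mathcal B$ and $\Hit$ have the same dimension $n=(g-1)\dim G+|D|\dim G/N$. Reduction by $T^D$ at regular elements $\Lambda_\alpha\in\ft^*$ gives the phase space of \cite{CHSV} with type A defects, and the Liouville form $\vartheta$ corresponds to the kinetic part of \eqref{LH}.

A point $a\in\Hit$ defines a cameral curve $\Cc\subset\ft^*\otimes K(D)$. It is a $W$-cover of $C$ and carries a tautological $W$-equivariant $\ft^*$-valued $1$-form $\phi$. Let $\Cc^\circ$ be the complement of the ramification points and of the preimage of $D$.

\begin{definition}
A \emph{regular Liouville torus} is a connected component $X$ of a fibre $h^{-1}(a)$ such that:
\begin{itemize}
\item[$(i)$] $a$ is transverse to the discriminant and has no branch point in $D$;
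\item[$(ii)$] for some open subscheme $M\subset\mathcal B$, the map $(\pi,h):T^*M\to M\times\Hit$ is \'etale at some point of $X$.
\end{itemize}
\end{definition}

Regular tori fill a dense open subset of $T^*M$ for every such $M$. Indeed, $(i)$ holds for general $a$ by Bertini's theorem. The nilpotent cone $h^{-1}(0)$ is isotropic \cite{Fa,Gi,BKV}, so a general $\mathcal P\in M$ has no non-zero nilpotent Higgs field. The map $h:T^*_{\mathcal P}M\to\Hit$ is then finite, and hence generically \'etale.

From now on we fix a regular torus $X$. The curve $\Cc$ is smooth. It is also connected: each root evaluated on $\phi$ is a section of a line bundle of positive degree, so it vanishes somewhere on each component, and every reflection therefore preserves every component. Since $W$ acts irreducibly on $\ft$, we obtain
\begin{equation}\label{irr}
\langle\nu,\kappa\rangle\neq0\quad\text{for all }0\ne\nu\in\ft\text{ and all non-zero $W$-equivariant $\ft^*$-valued $1$-forms $\kappa$ on }\Cc^\circ.
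\end{equation}

We recall the structure of the fibre from \cite{Fa,DG} and \cite[\S4]{Ng}. Every Higgs field in $h^{-1}(a)$ is regular at all points of $C$. Its centraliser is a commutative group scheme $J$ on $C$ which depends only on $a$ and which becomes the constant torus $T$ on $\Cc^\circ$. Twisting by $J$-torsors trivialised over $D$ makes $X$ a torsor under a semi-abelian variety $\mathcal J$, the neutral component of the group of such torsors. Its Lie algebra is $H^1(C,\fj(-D))$, where $\fj=\mathrm{Lie}\,J$. If $D$ is empty, then $\mathcal J$ is an abelian variety.

\subsection{The Abel--Jacobi map}

Let $\tilde x\in\Cc^\circ$ lie over $x$, and let $t$ be a local coordinate, in which we also write $x$ for the position of the point. For a cocharacter $\mu$ of $T$, let $u_\mu(\tilde x)$ be the $J$-torsor with transition function $\gamma=(t-x)^{-\mu}$ on a small circle around $x$. It is additive in $\mu$, and $u_{w\mu}(w\tilde x)=u_\mu(\tilde x)$.

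Let $\check\g$ be the Langlands dual Lie algebra, with Cartan subalgebra $\ft^*$. Its highest root $\lambda$ is the coroot of some root $\alpha$ of $G$. Since $G$ is adjoint, there is a cocharacter $\mu$ with $\alpha(\mu)=1$. Then $u_\lambda(\tilde x)=u_\mu(\tilde x)-u_\mu(s_\alpha\tilde x)$, and this lies in $\mathcal J$ because $\Cc^\circ$ is connected. We put
\[
u=u_\lambda:\Cc^\circ\to\mathcal J,\qquad \tau:X\times\Cc^\circ\to X,\quad \tau(p,\tilde x)=p+u(\tilde x).
\]
Thus $\tau$ modifies the bundle at $x$ in a way which keeps the Higgs field regular.

\begin{lemma}\label{lem:AJ}
$(i)$ We have $\tau^*\vartheta=\pr_1^*\vartheta+\pr_2^*\langle\lambda,\phi\rangle$.

$(ii)$ The differences of points of $u(\Cc^\circ)$ generate $\mathcal J$, and $u_*:H_1(\Cc^\circ,\QQ)\to H_1(\mathcal J,\QQ)=H_1(X,\QQ)$ is surjective.
\end{lemma}

\begin{proof}
By Serre duality, the invariant $1$-forms on $\mathcal J$ are the sections $\kappa$ of $\fj^*\otimes K(D)$. On $\Cc^\circ$ such a section is a $W$-equivariant $\ft^*$-valued form. Its value on a variation of the transition function is $\frac1{2\pi i}\oint\langle\kappa,\delta\gamma\,\gamma^{-1}\rangle$. For $\gamma=(t-x)^{-\lambda}$ we have $\delta\gamma\,\gamma^{-1}=\lambda\,\delta x/(t-x)$, so
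\begin{equation}\label{pullback}
u^*\kappa=\langle\lambda,\kappa\rangle .
\end{equation}
The Liouville form is given by the same contour integral with $L$ in place of $\kappa$, as in \eqref{LH}. At every point of $X$ the restriction of $L$ to $\fj$ is $\phi$. Hence $\vartheta|_X$ is the invariant form $\phi$, and $(i)$ follows.

By \eqref{pullback} and \eqref{irr}, no non-zero invariant form pulls back to zero. The connected subgroup generated by the differences is therefore all of $\mathcal J$. So a suitable alternating sum map $(\Cc^\circ)^{2k}\to\mathcal J$ is dominant. A dominant morphism of smooth irreducible varieties is surjective on rational $H_1$.
\end{proof}

\subsection{Opers and the Voros form}

Choose a principal $\mathfrak{sl}_2$-triple in $\check\g$, with nilpotent elements $\mathsf e$ and $\mathsf f$. Choose a homogeneous basis $\mathsf e_j$ of the centraliser of $\mathsf e$, with $\mathsf e_j$ of degree $d_j-1$. We use the Kostant slice $\mathsf f+\sum a_j\mathsf e_j$ to put coordinates on $\ft^*/W$, and hence to define $h$. Fix a projective connection $\mathsf s$ on $C$. The space $\Op$ of $\check\g$-opers with regular singularities on $D$ consists of the connections given in a local coordinate by
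\[
\dd+\Big(\mathsf f+\mathsf s\,\mathsf e+\sum_jv_j\mathsf e_j\Big)\dd x,\qquad v_j\in H^0\big(C,K(D)^{d_j}\big).
\]
We filter the polynomial algebra $\fz=\CC[\Op]$ by giving $v_j$ degree $d_j$, so that $\mathrm{gr}\,\fz=\CC[\Hit]$.

An \emph{$\hbar$-oper with limit $a$} is a homomorphism $\chi:\fz\to\CC\lau$ given by $v_j=\hbar^{-d_j}a_j(\hbar)$, where $a(\hbar)\in\Hit[[\hbar]]$ and $a(0)=a$. After a constant diagonal gauge transformation, its connection takes the form
\begin{equation}\label{hoper}
\hbar\nabla=\hbar\,\dd+A,\qquad A=\Big(\mathsf f+\hbar^2\mathsf s\,\mathsf e+\sum_ja_j(\hbar)\,\mathsf e_j\Big)\dd x .
\end{equation}

\begin{lemma}\label{lem:voros}
Over $\CC(\Cc)[[\hbar]]$, the connection \eqref{hoper} is gauge equivalent to $\hbar\,\dd+b$, where $b$ is a $\ft^*$-valued formal $1$-form with $b_0=\phi$. The gauge transformation is unique up to the maximal torus of the dual group. In particular, $\langle\lambda,b\rangle$ is unique up to equivalence.
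\end{lemma}

\begin{proof}
Take for $x$ a non-constant rational function on $C$. The leading term $A_0$ is conjugate to $\mathsf f\,\dd x+\phi$ by Kostant's theorem. Where $\phi$ is regular, the latter is conjugate to $\phi$ by a unipotent element. Suppose that the connection has been made diagonal modulo $\hbar^k$. A gauge transformation $\exp(\hbar^k\zeta)$ changes its term of order $k$ by $[\zeta,\phi]$. Since $\ad\phi$ is invertible on the root spaces, this removes the off-diagonal part. For uniqueness, the lowest off-diagonal term of a gauge transformation between two diagonal forms would have to commute with $\phi$.
\end{proof}

We call $b$ the \emph{Voros form} of $\chi$. The construction is algebraic in $a$ and $\phi$. It introduces poles on $\Cc^\circ$ only where $x$ fails to be a coordinate.

\subsection{Quantum Hamiltonians and the Hecke property}

Put $S=\mathcal B\times(C\setminus D)$. Let $\overline{\mathcal Z}$ be the stack of modifications $\mathcal P'$ of $\mathcal P$ at a point $x\notin D$, in relative position at most $\lambda$. Let $q:\overline{\mathcal Z}\to S$ and $r:\overline{\mathcal Z}\to\mathcal B$ record $(\mathcal P,x)$ and $\mathcal P'$, respectively. The map $q$ is \'etale locally a product whose fibre is a Schubert variety $\overline{\mathrm{Gr}}_\lambda$ in the affine Grassmannian. The open part $\mathcal Z$, where the relative position is exactly $\lambda$, is smooth over $S$ of some relative dimension $m$. For a $\mathcal D$-module $\mathcal M$ on $\mathcal B$ put
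\[
\mathsf T\mathcal M=\mathcal H^0q_*\big(\mathrm{IC}\otimes r^*\mathcal M\big),
\]
where $\mathrm{IC}$ is the intersection cohomology $\mathcal D$-module of $\overline{\mathcal Z}$. Let $\mathcal K$ be the Pfaffian square root of the canonical bundle of $\mathcal B$.

\begin{theorem}[Beilinson--Drinfeld]\label{thm:BD}
$(i)$ There is a filtered homomorphism from $\fz$ to the algebra of global differential operators on $\mathcal K$ whose associated graded is $h^*$.

$(ii)$ Let $\mathcal M$ be the sheaf of differential operators from $\mathcal K$ to $\mathcal O_{\mathcal B}$. It is a left $\mathcal D$-module on which $\fz$ acts from the right. Let $\mathcal V$ be the adjoint bundle of the universal oper, with its connection along $C\setminus D$. There is a $\fz$-linear isomorphism of $\mathcal D_S$-modules
\[
\mathsf T\mathcal M\cong\mathcal M\otimes_{\fz}\mathcal V .
\]

$(iii)$ The line bundle $\Omega^m_{\mathcal Z/S}\otimes r^*\mathcal K^{-1}$ is pulled back from $S$.
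\end{theorem}

For $D=\emptyset$, parts $(i)$ and $(ii)$ are the main results of \cite[\S\S3 and 5]{BD}, which build on \cite{FF}. They are obtained by localisation from statements about the vacuum module at $x$, and these do not involve the marked points. For the version with level structures see \cite{Fr2,Zh}. Part $(iii)$ is also due to \cite{BD}, and is stated in \cite[Theorem 1.1]{EFK}.

\begin{remark}
The literature differs on the sign of $L$ and on whether $\mathcal V$ or its dual appears in $(ii)$. These choices are related by the diagram automorphism $-w_0$ of $\check\g$. It preserves $\Op$ and does not change the flat bundle $\mathcal V$. So Theorem \ref{thm:BD} holds as stated with our conventions. This is the reason for working with the adjoint representation.
\end{remark}

Let $\hat H_1,\dots,\hat H_n$ be the images of homogeneous linear coordinates on $\Op$. These may be chosen to quantise the Hamiltonians $H_i$ in \eqref{LH}. An $\hbar$-oper $\chi$ with limit $a$ is the same thing as a choice of energies $E_i=\hbar^{n_i}\chi(\hat H_i)\in\CC[[\hbar]]$ which reduce to the classical ones on $X$. We shrink $M$ so that it is affine and $\mathcal K$ is trivial on it. Proposition \ref{prop:WKB} then gives a formal $1$-form $\varpi$, regular on a dense affine open subset $X^\circ\subset X$ along which $(\pi,h)$ is \'etale.

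\section{The effective Lagrangian 1-form of Hitchin's system}

\subsection{The Hecke saddle point}

Choose a dense affine open subset $Y\subset X^\circ\times\Cc^\circ$ with $\tau(Y)\subset X^\circ$. It is \'etale over $S$. Consider
\[
U=Y\times_S\mathcal Z\times_{\mathcal B}X^\circ .
\]
A point of $U$ consists of a point $(\mathcal P,L,\tilde x)\in Y$, a modification $\mathcal P'$ of $\mathcal P$ at $x$ in relative position $\lambda$, and a Higgs field $L'$ such that $(\mathcal P',L')\in X^\circ$. We write $r:U\to X^\circ$ for the last projection. The map $U\to Y$ is smooth. Since $\lambda$ and $-\lambda$ are $W$-conjugate, the translation by $u(\tilde x)$ defines a section $\sigma$ of it, with $r\circ\sigma=\tau$.

\begin{proposition}\label{prop:saddle}
The restriction of $r^*\vartheta$ to the fibres of $U\to Y$ vanishes on $\sigma(Y)$, and its Hessian there is non-degenerate.
\end{proposition}

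\begin{proof}
Fix $(\mathcal P,L,\tilde x)\in Y$. Take a coordinate $t$ centred at $x$, and trivialise $\mathcal P$ on the formal disc so that $L=\phi$. The modifications $\mathcal P'$ form a single orbit of $G[[t]]$. The tangent space to the fibre is therefore spanned, at every point, by the elements $\xi\in\g[[t]]$. On such an element $r^*\vartheta$ takes the value $\pm\Res_x\langle L',\xi\rangle$, where $L'$ is written in the trivialisation of $\mathcal P$.

It follows that the zero scheme of $r^*\vartheta$ on the fibre is defined by the condition that $L'$ be regular at $x$ as a Higgs field on $\mathcal P$. This holds at $\sigma$, where $L'=L$.

The kernel of the Hessian is the tangent space to this zero scheme. Consider a tangent vector. Along it, $L'$ is a first-order deformation of $L$ in $T^*_{\mathcal P}M$ with constant image $a$ under $h$. Since $(\pi,h)$ is \'etale at $(\mathcal P,L)$, this deformation is trivial.

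Let $\xi\in\g[[t]]$ represent the deformation of $\mathcal P'$. The undeformed bundle $\ad\mathcal P'$ is given on the disc by a lattice $\g'\subset\g(\!(t)\!)$, which is the sum of $\ft[[t]]$ and of lattices in the root spaces. Identify $\g^*$ with $\g$. The fixed field $\phi$ must remain regular on the deformed bundle, which means that $[\xi,\phi]\in\g'\,\dd t$. As $\tilde x$ is unramified, every root takes an invertible value on $\phi/\dd t$. Hence $\xi\in\g'$, and $\mathcal P'$ is not deformed either. The tangent vector is therefore zero.
\end{proof}

\subsection{The main identity}

\begin{theorem}\label{thm:main}
Let $X$ be a regular Liouville torus over $a$, and let $\chi$ be an $\hbar$-oper with limit $a$. Let $\varpi$ be the formal $1$-form on $X$ determined by the energies $\chi$, and let $b$ be the Voros form of $\chi$. Then on $X\times\Cc^\circ$ we have
\begin{equation}\label{main}
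\tau^*\varpi\;\simeq\;\pr_1^*\varpi+\pr_2^*\langle\lambda,b\rangle .
\end{equation}
\end{theorem}

\begin{proof}
We shrink $Y$, and replace $U$ by an affine neighbourhood of $\sigma(Y)$, so that fibre coordinates exist and the line bundles below are trivial. By Proposition \ref{prop:saddle}, Lemma \ref{lem:gauss} applies to $\eta=r^*\varpi$. The resulting form on $Y$ is
\begin{equation}\label{Theta}
\Theta=\tau^*\varpi-\tfrac\hbar2\,\dd\log\det Q\;\simeq\;\tau^*\varpi .
\end{equation}

\medskip\noindent\emph{Step 1: the Hecke transform of the wave function.}
Applying differential operators to $e_\varpi$ defines a $\mathcal D$-linear map
\[
\psi:\Gamma(X^\circ,\mathcal M)\longrightarrow\mathcal O(X^\circ)\lau\,e_\varpi .
\]
By \eqref{eigen}, it intertwines the right action of $\fz$ with multiplication by $\chi$.

Restriction from $\overline{\mathcal Z}$ to $U$ maps $\Gamma(Y,\mathsf T\mathcal M)$ to the direct image of $r^*\mathcal M$ along $U\to Y$. The variety $U$ is affine and smooth over $Y$, and $\mathrm{IC}$ is trivial on it. So the target is the space of relative $m$-forms on $U$ with values in $r^*\mathcal M$, modulo exact ones. Composing with $\psi$ and then with $\int_\sigma$, we obtain a map
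\[
I:\Gamma(Y,\mathsf T\mathcal M)\longrightarrow\mathcal E(\Theta).
\]
It is $\mathcal D_Y$-linear, and it intertwines $\fz$ with $\chi$.

\medskip\noindent\emph{Step 2: the map $I$ is not zero.}
By Theorem \ref{thm:BD}$(iii)$, there is a nowhere vanishing section $s$ of $\Omega^m_{\mathcal Z/S}\otimes r^*\mathcal K^{-1}$ on $Y\times_S\mathcal Z$. The Schubert variety $\overline{\mathrm{Gr}}_\lambda$ is normal with rational singularities \cite[Theorem 8.2.2]{Ku}, and the complement of its open orbit has codimension at least two. Hence $s$ extends over $Y\times_S\overline{\mathcal Z}$ as a section of the relative dualising sheaf tensored with $r^*\mathcal K^{-1}$. Moreover, this dualising sheaf is the direct image of the canonical sheaf of a resolution. The latter is the lowest Hodge piece of the right $\mathcal D$-module $\mathrm{IC}$ \cite{Sa}, and in particular a subsheaf of it.

Through the inclusion $\mathcal K^{-1}\subset\mathcal M$ of the operators of order zero, $s$ therefore defines a class $[s]\in\Gamma(Y,\mathsf T\mathcal M)$. Its restriction to $U$ is represented by $s$ itself, and $\psi$ sends it to a nowhere vanishing relative volume form times $e_{r^*\varpi}$. By \eqref{gauss leading}, $I([s])\ne0$.

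\medskip\noindent\emph{Step 3: the equations satisfied by the transform.}
By Theorem \ref{thm:BD}$(ii)$, we may regard $I$ as a map on $\mathcal M\otimes_\fz\mathcal V$. This module is generated over $\mathcal D_Y$ by the elements $1\otimes v$, where $1$ is the generator of $\mathcal K^{-1}$. By Step 2, the map $v\mapsto I(1\otimes v)$ is not zero.

Since it intertwines $\fz$ with $\chi$, it extends to a non-zero $\CC(\Cc)\lau$-linear map $I'$ from the adjoint connection of $\chi$ to $\mathcal E(\Theta)$. The map $I'$ commutes with differentiation along $\Cc$. Its values are joint eigenvectors, with eigenvalue $\chi$, of the Hamiltonians acting along $X$, because $\hat H_i(1\otimes v)=1\otimes\hat H_iv$.

By Lemma \ref{lem:voros}, the adjoint connection has a basis of weight vectors. A vector $v$ of weight $\nu$ in this basis satisfies $\hbar\nabla v=\langle\nu,b\rangle v$. Choose one such that $I'(v)=fe_\Theta\ne0$, and put
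\[
\Theta'=\Theta+\hbar\,\dd\log f .
\]
This is a closed formal $1$-form, equivalent to $\tau^*\varpi$ by \eqref{Theta}. Its leading term is $\tau^*\vartheta$.

The equation along $\Cc$ says that the $\Cc$-component of $\Theta'$ is $\langle\nu,b\rangle$. Comparing leading terms with Lemma \ref{lem:AJ}$(i)$ gives $\langle\nu-\lambda,\phi\rangle=0$. So $\nu=\lambda$, by \eqref{irr}.

The equations along $X$ say that the $X$-component of $\Theta'$ solves \eqref{eigen}. Its leading term is $\vartheta$, again by Lemma \ref{lem:AJ}$(i)$. By the uniqueness in Proposition \ref{prop:WKB}, over the field of constants $\CC(\Cc)$, this component is $\varpi$. Thus $\Theta'$ equals the right-hand side of \eqref{main}.
\end{proof}

\subsection{Periods}

\begin{theorem}\label{thm:periods}
In the setting of Theorem \ref{thm:main}, the forms $\varpi_k$ with $k\ne1$ have no residues, and so define classes in $H^1(X,\CC)$. Let $c$ be a cycle in $\Cc^\circ$ avoiding the poles of $b$, and let $p\in X$ be such that $p+u(c)\subset X^\circ$. Then
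\begin{align*}
\oint_{p+u(c)}\varpi_k&=\oint_c\langle\lambda,b_k\rangle\qquad\text{for }k\neq1,\\
\oint_{p+u(c)}\varpi_1&\equiv\oint_c\langle\lambda,b_1\rangle\pmod{\pi i\ZZ}.
\end{align*}
The cycles $p+u(c)$ span $H_1(X,\QQ)$. In particular, for $k\ne1$ the class of $\varpi_k$ is determined by $b_k$.
\end{theorem}

\begin{proof}
The form $\varpi_0$ is regular on $X$. Let $k\ge2$, and restrict \eqref{main} to $X\times\{\tilde x\}$ for a general $\tilde x$. It shows that $\varpi_k$ and its translate by $u(\tilde x)$ differ by an exact form. The divisor of residues of $\varpi_k$ is therefore invariant under $u(\tilde x)$. By Lemma \ref{lem:AJ}$(ii)$, its support is invariant under $\mathcal J$, so it is empty.

Next restrict \eqref{main}, at a given order $k$, to $\{p\}\times\Cc^\circ$ for a general $p$, and integrate over a small perturbation of $c$. This gives the stated formulas. They extend to all admissible $p$ because the periods of a closed form are locally constant in $p$. The spanning statement is Lemma \ref{lem:AJ}$(ii)$.
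\end{proof}

\subsection{The Yang--Yang function}

In this subsection $D$ is empty. Then $\fj$ is the sheaf of $W$-equivariant $\ft$-valued functions on $\Cc$ \cite{DG}. The invariant forms on $\mathcal J$ are therefore all the holomorphic $W$-equivariant $\ft^*$-valued forms on $\Cc$. The map $u$ extends to $\Cc$. By \eqref{pullback} and the Hodge decomposition, it gives an isomorphism
\begin{equation}\label{H1}
u^*:H^1(X,\CC)\overset{\cong}{\longrightarrow}\big\{\langle\lambda,\kappa\rangle\ :\ \kappa\in H^1(\Cc,\ft^*)^W\big\}.
\end{equation}
The intersection form of $\Cc$ restricts to a polarisation of $X$. Choose a symplectic basis $\mathsf A_i,\mathsf B^i$ of $H_1(X,\QQ)$, and write its elements as rational combinations of cycles $u(c)$.

Let $a$ vary in a small ball, with $X$ in a continuous family of regular tori, and take the $\hbar$-oper with $a(\hbar)=a$. Define the \emph{quantum periods}
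\[
\mathsf a_i=\oint_{\mathsf A_i}\varpi,\qquad \mathsf a^i_{\rm D}=\oint_{\mathsf B^i}\varpi .
\]
By Theorem \ref{thm:periods}, they equal the corresponding periods of $\langle\lambda,b\rangle$, up to constants in $\pi i\hbar\QQ$. In particular, they are power series in $\hbar$ with coefficients holomorphic in $a$.

\begin{theorem}\label{thm:YY}
The $\mathsf a_i$ are formal local coordinates on the space of opers. There is a series $\mathcal Y(\mathsf a,\hbar)$ with holomorphic coefficients, unique up to a constant, such that
\[
\mathsf a^i_{\rm D}=\frac{\partial\mathcal Y}{\partial\mathsf a_i},\qquad i=1,\dots,n .
\]
Thus the Voros periods embed the space of opers locally as a Lagrangian submanifold, and its generating function $\mathcal Y$ generates the Bohr--Sommerfeld periods of the quantum Hitchin system to all orders.
\end{theorem}

\begin{proof}
Over $\Cc^\circ$, Lemma \ref{lem:voros} splits the adjoint bundle of the oper canonically into a diagonal and an off-diagonal part. The two parts are orthogonal for the invariant form $(\,,\,)$ on $\check\g$. The operator $\hbar\nabla$ acts as $\hbar\,\dd$ on the first, and it is invertible on the second because $\ad\phi$ is.

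A variation $\delta a$ changes \eqref{hoper} by a global holomorphic $1$-form $\delta A$ with values in the adjoint bundle. Write
\[
\delta A=\kappa+\hbar\nabla\theta ,
\]
with $\kappa$ diagonal and $\theta$ off-diagonal. The coefficients of $\kappa$ and $\theta$ are rational on $\Cc$ and regular on $\Cc^\circ$, and $\kappa$ is $W$-equivariant. Differentiating the gauge transformation of Lemma \ref{lem:voros} shows that $\kappa-\delta b$ is exact. So the derivatives of the quantum periods are the periods of $\langle\lambda,\kappa\rangle$.

By Lemma \ref{lem:local}, near each branch point there is a holomorphic section $\zeta$ of the adjoint bundle, a power series in $\hbar$, such that $\nabla\zeta=\delta A$. Taking the two components gives
\begin{equation}\label{components}
\dd\zeta^{\rm diag}=\kappa,\qquad \zeta^{\rm off}=\hbar\,\theta .
\end{equation}
In particular, $\kappa$ has no residues and defines a class in $H^1(\Cc,\ft^*)^W[[\hbar]]$.

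Its leading term $\kappa_0=\delta\phi$ is holomorphic, by the last statement of Lemma \ref{lem:local}, and it vanishes only if $\delta a=0$. A holomorphic form on $X$ is determined by its $\mathsf A$-periods. By \eqref{H1}, the $\mathsf a_i$ are therefore coordinates.

Now take two variations, distinguished by a prime. The form $(\zeta,\delta'A)$ is holomorphic near each branch point. By \eqref{components}, at each ramification point of $\Cc$ we have
\[
\Res\,(\zeta^{\rm diag},\kappa')=-\hbar\Res\,(\theta,\delta'A).
\]
The form $(\theta,\delta'A)$ is globally defined on $\Cc$, with poles only at these points, so its residues sum to zero. By Riemann's bilinear relations, the sum of the left-hand sides is a non-zero multiple of the cup product $\int_{\Cc}([\kappa]\wedge[\kappa'])$, which therefore vanishes.

By $W$-equivariance and Schur's lemma, the intersection number of $\langle\lambda,\kappa\rangle$ and $\langle\lambda,\kappa'\rangle$ is a constant multiple of this cup product. In view of \eqref{H1}, its vanishing means that $\sum_i\dd\mathsf a_i\wedge\dd\mathsf a^i_{\rm D}=0$. The Poincar\'e lemma, applied order by order, gives $\mathcal Y$.
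\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Rational Gaudin hierarchy}

Let $C=\mathbb P^1$ and $|D|\ge3$, and take the component of the trivial bundle. Then $M$ is an open subset of $(G/N)^D/G$, and the $\hat H_i$ are the higher Gaudin Hamiltonians of \cite{FFR}, acting as differential operators. Theorem \ref{thm:periods} computes their Bohr--Sommerfeld periods from a Fuchsian equation on the line. This applies equally to the exceptional groups. In types $B$ and $C$, the equation which appears has the dual type.

For $G=PGL_l$, and on any curve, the oper is a scalar differential operator of order $l$. If its WKB solutions are $\exp(\hbar^{-1}\int S_j\,\dd x)$, then $\langle\lambda,b\rangle$ is equivalent to the difference $(S_j-S_{j'})\dd x$ with leading term $\langle\lambda,\phi\rangle$. For $l=2$ and the operator $\hbar^2\partial_x^2-V(x,\hbar)$, solving the Riccati equation and integrating by parts gives
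\[
\oint_{u(c)}\varpi\equiv2\oint_c\Big(\sqrt V+\frac{\hbar^2\,V''}{48\,V^{3/2}}+O(\hbar^4)\Big)\dd x\pmod{\pi i\hbar\ZZ}.
\]
This is the formula expected from Sklyanin's separation of variables \cite{Sk,Fr1}.

\subsection{The two elliptic Gaudin hierarchies}

All regular tori over a given $a$ are torsors under the same group $\mathcal J$, so their homology groups are identified. The right-hand side of \eqref{main intro} depends only on the oper. This gives the following.

\begin{corollary}\label{cor}
For a given $\hbar$-oper, the periods of $\varpi$ on the cycles $u(c)$ are the same, modulo $\pi i\hbar\ZZ$, on all regular tori over its limit. In particular, they do not depend on the topological type of the bundle.
\end{corollary}

In \cite[\S5.2]{CHSV} the authors ask how the elliptic Gaudin model with a dynamical $r$-matrix is related to the one built from Belavin's $r$-matrix. For $g=1$ and $G=PGL_l$, these are the Hitchin systems on the components of degree $0$ and degree $1$, and classically they are related by a Hecke modification \cite{LOZ}. Corollary \ref{cor} shows that, for regular semisimple residues, their quantum periods agree to all loops.

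\section{Conclusion and outlook}

We have determined the effective Lagrangian $1$-form of Hitchin's system on every regular Liouville torus, up to total derivatives and a Maslov sign. Classically, its restriction to a Hecke orbit is the eigenvalue of the Lax matrix. To all loops, this eigenvalue is replaced by the Voros form of the Langlands dual oper. The Feynman diagrams at the Hecke saddle point are never evaluated, because their sum is a series of rational functions and so does not contribute to periods.

Three problems remain open here. The first is to allow irregular defects and non-regular orbits, which would include the periodic Toda chains and the spinless elliptic Calogero--Moser system. The saddle point analysis is local at the Hecke point, but the description of the tori would have to be redone. The second is to compare the Stokes phenomena of the two sides of \eqref{main}, which would be needed for the non-perturbative conjecture of \cite{NRS}. The third is to derive $\varpi$ directly from the Feynman rules of $3$d mixed BF theory with line defects. Theorem \ref{thm:periods} gives the answer that such a computation must reproduce.

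\appendix

\section{Local solvability at a branch point}\label{app}

Let $x$ be a coordinate centred at a branch point of $a$. The cameral curve has a local coordinate $y$ with $y^2=x$. Exactly one pair of roots of $\check\g$ vanishes on $\phi$ at $y=0$, and it does so to first order. Let $\mathsf r$ be the corresponding reflection. Write the connection matrix in \eqref{hoper} as $\sum_k\hbar^kA_k\,\dd x$.

\begin{lemma}\label{lem:local}
For every $F\in\check\g[[x,\hbar]]$ there is a $\zeta\in\check\g[[x,\hbar]]$ with $\nabla\zeta=F\,\dd x$. The leading term $\zeta_0$ commutes with $A_0$, and its diagonal form lies in $\ft^*[[y]]$.
\end{lemma}

\begin{proof}
The equation is $\hbar\zeta'+\sum_k\hbar^k[A_k,\zeta]=\hbar F$. It suffices to solve it modulo $\hbar^2$, since the error can then be removed in the same way. We therefore need $\zeta_0$ and $\zeta_1$ such that
\[
[A_0,\zeta_0]=0,\qquad \zeta_0'+[A_1,\zeta_0]+[A_0,\zeta_1]=F_0 .
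\]
The element $A_0$ is regular at $x=0$. By Kostant's theorem, its centraliser $\mathfrak c\subset\check\g[[x]]$ is abelian and is freely generated by the gradients of the basic invariants at $A_0$. The image of $\ad A_0$ is the orthogonal complement of $\mathfrak c$, and it contains $[A_1,\mathfrak c]$. So it is enough to prove that the map
\begin{equation}\label{surj}
\mathfrak c\longrightarrow\mathrm{Hom}_{\CC[[x]]}\big(\mathfrak c,\CC[[x]]\big),\qquad \zeta_0\longmapsto(\zeta_0',\,\cdot\,)
\end{equation}
is surjective.

Diagonalise $A_0$ over $\CC(\!(y)\!)$. This does not change \eqref{surj}, because it adds to $\zeta_0'$ a commutator with $\zeta_0$, which is orthogonal to $\mathfrak c$. The gradients become $\mathsf r$-invariant elements of $\ft^*[[y]]$. Their determinant is proportional to the product of the positive roots evaluated on $\phi/\dd x$, which is $y$ times a unit. Hence
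\[
\mathfrak c=\ft^*_+\,\CC[[x]]\;\oplus\;\ft^*_-\,y\,\CC[[x]],
\]
where $\ft^*_\pm$ are the eigenspaces of $\mathsf r$. On the first summand, \eqref{surj} is $f\mapsto f'$. On the second it is $yf\mapsto y\,(yf)'=\frac12f+xf'$. Both maps are surjective onto $\CC[[x]]$.
\end{proof}

\begin{thebibliography}{CHSV}\small

\bibitem[Ar]{Ar} D.~Arinkin, \emph{Moduli of connections with a small parameter on a curve}, arXiv:math/0409373.

\bibitem[BKV]{BKV} D.~Baraglia, M.~Kamgarpour and R.~Varma, \emph{Complete integrability of the parahoric Hitchin system}, Int. Math. Res. Not. (2019).

\bibitem[BD]{BD} A.~Beilinson and V.~Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[CHSV]{CHSV} V.~Caudrelier, D.~Harland, A.~A.~Singh and B.~Vicedo, \emph{The 3d mixed BF Lagrangian 1-form: a variational formulation of Hitchin's integrable system}, arXiv preprint (2025).

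\bibitem[DG]{DG} R.~Donagi and D.~Gaitsgory, \emph{The gerbe of Higgs bundles}, Transform. Groups \textbf{7} (2002).

\bibitem[DP]{DP} R.~Donagi and T.~Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. \textbf{189} (2012).

\bibitem[EFK]{EFK} P.~Etingof, E.~Frenkel and D.~Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. \textbf{172} (2023).

\bibitem[Fa]{Fa} G.~Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. \textbf{2} (1993).

\bibitem[FF]{FF} B.~Feigin and E.~Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Int. J. Mod. Phys. A \textbf{7}, Suppl. 1A (1992).

\bibitem[FFR]{FFR} B.~Feigin, E.~Frenkel and N.~Reshetikhin, \emph{Gaudin model, Bethe ansatz and critical level}, Commun. Math. Phys. \textbf{166} (1994).

\bibitem[Fr1]{Fr1} E.~Frenkel, \emph{Affine algebras, Langlands duality and Bethe ansatz}, arXiv:q-alg/9506003.

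\bibitem[Fr2]{Fr2} E.~Frenkel, \emph{Ramifications of the geometric Langlands program}, Lecture Notes in Math. \textbf{1931}, Springer (2008).

\bibitem[GW]{GW} D.~Gaiotto and E.~Witten, \emph{Gauge theory and the analytic form of the geometric Langlands program}, Ann. Henri Poincar\'e \textbf{25} (2024).

\bibitem[Gi]{Gi} V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. \textbf{109} (2001).

\bibitem[H]{H} N.~Hitchin, \emph{Stable bundles and integrable systems}, Duke Math. J. \textbf{54} (1987).

\bibitem[KN]{KN} S.~D.~King and F.~W.~Nijhoff, \emph{Quantum variational principle and quantum multiform structure: the case of quadratic Lagrangians}, Nucl. Phys. B \textbf{947} (2019).

\bibitem[KT]{KT} K.~K.~Kozlowski and J.~Teschner, \emph{TBA for the Toda chain}, arXiv:1006.2906.

\bibitem[Ku]{Ku} S.~Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Birkh\"auser (2002).

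\bibitem[KS]{KS} V.~B.~Kuznetsov and E.~K.~Sklyanin, \emph{On B\"acklund transformations for many-body systems}, J. Phys. A \textbf{31} (1998).

\bibitem[LOZ]{LOZ} A.~Levin, M.~Olshanetsky and A.~Zotov, \emph{Hitchin systems -- symplectic Hecke correspondence and two-dimensional version}, Commun. Math. Phys. \textbf{236} (2003).

\bibitem[LN]{LN} S.~Lobb and F.~W.~Nijhoff, \emph{Lagrangian multiforms and multidimensional consistency}, J. Phys. A \textbf{42} (2009).

\bibitem[MM]{MM} A.~Mironov and A.~Morozov, \emph{Nekrasov functions and exact Bohr--Sommerfeld integrals}, JHEP \textbf{04} (2010) 040.

\bibitem[NRS]{NRS} N.~Nekrasov, A.~Rosly and S.~Shatashvili, \emph{Darboux coordinates, Yang--Yang functional, and gauge theory}, Nucl. Phys. B Proc. Suppl. \textbf{216} (2011).

\bibitem[NS]{NS} N.~Nekrasov and S.~Shatashvili, \emph{Quantization of integrable systems and four dimensional gauge theories}, arXiv:0908.4052.

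\bibitem[Ng]{Ng} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010).

\bibitem[PG]{PG} V.~Pasquier and M.~Gaudin, \emph{The periodic Toda chain and a matrix generalization of the Bessel function recursion relations}, J. Phys. A \textbf{25} (1992).

\bibitem[Sa]{Sa} M.~Saito, \emph{On Koll\'ar's conjecture}, Proc. Sympos. Pure Math. \textbf{52}, Part 2 (1991).

\bibitem[Sk]{Sk} E.~K.~Sklyanin, \emph{Separation of variables: new trends}, Prog. Theor. Phys. Suppl. \textbf{118} (1995).

\bibitem[Te]{Te} J.~Teschner, \emph{Quantisation conditions of the quantum Hitchin system and the real geometric Langlands correspondence}, arXiv:1707.07873.

\bibitem[Vo]{Vo} A.~Voros, \emph{The return of the quartic oscillator. The complex WKB method}, Ann. Inst. H. Poincar\'e A \textbf{39} (1983).

\bibitem[Ya]{Ya} S.~Yanagida, \emph{Cohomology and quantization of Lagrangian multiforms for the KdV hierarchy}, arXiv:2612.05987.

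\bibitem[Zh]{Zh} X.~Zhu, \emph{Frenkel--Gross' irregular connection and Heinloth--Ng\^o--Yun's are the same}, Selecta Math. \textbf{23} (2017).

\end{thebibliography}

\end{document}
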